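# Non-partitionable spheres and polynomial gaps between free resolutions and Stanley decompositions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Clark and Tchernev [CT] aim to control the homological properties of monomial ideals through topological combinatorics. They show that every minimal resolution is supported on an hcw-poset. Their poset is extracted from the resolution, and they ask how to obtain it directly. Canonical minimal resolutions have since been built by Eagon–Miller–Ordog and by Tchernev, using linear algebra over a field. The underlying question remains: *does a short free resolution always have a combinatorial explanation?*

The best-known precise form of this question is Stanley's. Let $S=\Bbbk[x_1,\dots,x_n]$ and let $M$ be a quotient of monomial ideals. A *Stanley decomposition* writes $M$ as a finite direct sum of spaces $u\,\Bbbk[Z]$, each free over $\Bbbk[Z]$, where $u$ is a monomial and $Z$ is a set of variables. The *Stanley depth* $\operatorname{sdepth}M$ is the largest attainable value of $\min|Z|$. Put $\operatorname{spd}M=n-\operatorname{sdepth}M$.

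Stanley (1982) conjectured that $\operatorname{sdepth}M\ge\operatorname{depth}M$, that is,
$$\operatorname{spd}M\le \operatorname{pd}M .$$
For face rings of Cohen–Macaulay complexes, this is his 1979 conjecture that such complexes are *partitionable*: they are disjoint unions of intervals whose tops are facets.

### Previous results

Duval, Goeckner, Klivans and Martin [DGKM] found a non-partitionable Cohen–Macaulay complex, with $\operatorname{spd}S/I=\operatorname{pd}S/I+1$. Juhnke-Kubitzke and Venturello found a balanced one. These examples are not manifolds. To my knowledge (I could not search the literature), the following remained open.

1. Are all simplicial balls and spheres partitionable?
2. Does Stanley's conjecture hold for ideals, $M=I$?
3. Is $\operatorname{spd}S/I\le\operatorname{pd}S/I+1$ always?
4. Does the Betti poset, studied in [CT, §6], determine $\operatorname{spd}$? Katthän [K] conjectured this and showed that it implies (2) and (3).
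5. Is $\operatorname{sdepth}I\ge\operatorname{sdepth}S/I$, as Herzog [H] conjectured?

The largest related gap I know is a factor of $3/2$. Matoušek and Tancer [MT] found $2d$-Leray complexes that are not $(3d-1)$-collapsible.

### New results

All five questions have negative answers.

**Theorem A.** There is a non-partitionable PL $124$-ball with $246$ vertices. Moreover, there is $\varepsilon>0$ such that for every large $d$ some simplicial PL $(d-1)$-sphere $\Sigma$ has $\operatorname{sdepth}\Bbbk[\Sigma]\le(1-\varepsilon)d$. In particular, **non-partitionable spheres exist**, and Stanley's conjecture fails for Gorenstein rings.

**Theorem B.** There is $\alpha>1$ such that, for arbitrarily large $d$, some squarefree monomial ideal $I$ satisfies, over every field,
$$\operatorname{pd}S/I\le d,\qquad \operatorname{spd}I\ge d^{\alpha},\qquad \operatorname{spd}S/I\ge d^{\alpha}.$$

Thus $\operatorname{spd}\le\operatorname{pd}$ fails even up to a constant factor. Monomial prime filtrations give Stanley decompositions, so every resolution of $S/I$ assembled from the Koszul complexes of such a filtration has length at least $d^\alpha$. Collapses also give Stanley decompositions, so Alexander duality yields $d$-Leray complexes that are not $k$-collapsible for any $k<d^\alpha$.

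**Theorem C.** There is an explicit squarefree monomial ideal in $286$ variables with $\operatorname{pd}I\le2<\operatorname{spd}I$ over every field.

**Theorem D.** The difference $\operatorname{sdepth}S/I-\operatorname{sdepth}I$ is unbounded above on squarefree monomial ideals.

The last theorem returns to the supporting spaces of [CT]. They cannot be chosen independently of the field with even approximately the right dimension. For a fixed field, a shift by one always permits a CW-complex, despite Velasco's counterexample to the unshifted statement.

**Theorem E.**

(a) For each $j\ge 0$ there is a squarefree monomial ideal with projective dimension $3(6^j-1)/5$ in characteristic $2$ and $(5^j-1)/2$ in all other characteristics.

(b) For every field and every nonzero proper monomial ideal $I$, the minimal free resolution of $S/I$ is the homogenized cellular chain complex of a finite labeled CW-complex relative to a base vertex.

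I do not construct a canonical hcw-poset. The constants $\varepsilon$ and $\alpha-1$ obtained here are very small, and I do not know whether $\operatorname{spd}$ is bounded by some function of $\operatorname{pd}$.

## 2. Preliminaries

Identify subsets of a finite set $V$ with $0/1$ vectors. An *interval* $C=[R,T]$, with *bottom* $R$ and *top* $T$, is then a product of nonempty subsets of $\{0,1\}$. Put
$$\operatorname{corank}C=|V\setminus T|,\qquad \operatorname{codim}C=|R|+|V\setminus T|.$$
If $V$ is divided into blocks, every interval is a product of intervals, one per block. We often *slice* a family of disjoint intervals by fixing all blocks except the $i$th. The members meeting the slice have pairwise disjoint $i$th factors.

An up-set in $2^V$ defines a squarefree monomial ideal. For a difference $\mathcal A$ of nested up-sets, let $M(\mathcal A)$ be the quotient of the two ideals. For a simplicial complex this is its face ring. Herzog, Vladoiu and Zheng [HVZ] proved that
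$$\operatorname{spd}M(\mathcal A)=\min_{\mathcal P}\max_{C\in\mathcal P}\operatorname{corank}C, \tag{1}$$
where $\mathcal P$ ranges over the partitions of $\mathcal A$ into intervals.

For a complex $\Gamma$ on $V$, put $I^\Gamma=(x^{V\setminus F}:F\in\Gamma)$. By complementation in (1), $\operatorname{spd}I^\Gamma$ is the least $k$ such that $\Gamma$ has an interval partition with all bottoms of size at most $k$. The same holds for $\operatorname{spd}S/I^\Gamma$ and the non-faces of $\Gamma$.

Let $\delta(M)$ be the largest total degree of a basis element in the minimal free resolution of $M$. In a short exact sequence, $\delta$ of any term is at most the maximum of $\delta$ on the other two, by the long exact sequence for Tor. Also, $\delta$ is additive under tensor products in disjoint variables.

### A configuration on six points

In $\Omega=2^{[6]}$, let $U$ be the up-set generated by $12,23,14,34,15,26$. Let $W\subset U$ be the up-set generated by $34,135,246$. Put
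$$A=\Omega\setminus U,\qquad Q=U\setminus W,\qquad X=A\cup Q.$$
The pair $(X,A)$ is a relabeling of the small relative complex in [DGKM]. The facets of $A$ are $136,356,456,245$. The family $Q$ consists of
$$\begin{gathered}12,\ 14,\ 15,\ 23,\ 26;\\ 123,\ 124,\ 125,\ 126,\ 145,\ 146,\ 156,\ 235,\ 236,\ 256;\\ 1256,\ 1236,\ 2356,\ 1245,\ 1456.\end{gathered}$$
Set $Y=\{146,124,123,235\}$ and $Z=\{14,12,23\}$.

**Lemma 1.**

(a) $X$ is a PL $3$-ball, and $A$ is a disc in its boundary. Counting the empty face, $|A|=20$.

(b) Every interval contained in $Q$ has codimension at least $4$ and contains at most one element of $Y$. If it has codimension $4$ and meets $Y$, its bottom lies in $Z$.

(c) $Q$ has no interval partition in which all tops have size $4$.

(d) Over every field, $\operatorname{pd}M(Q)\le2$, and each of $M(A),M(Q),M(W)$ has $\delta\le4$.

*Proof.* (a) The displayed order of the five tetrahedra is a shelling. Every triangle lies in at most two of them, and each triangle of $A$ lies in exactly one. So $X$ is a shellable pseudomanifold with nonempty boundary, hence a PL ball. The four triangles of $A$ form a strip with $1+6+9+4$ faces.

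(b) Sets in $Q$ have size $2$, $3$ or $4$. Each tetrahedron contains at most one member of $Y$. Every $2$-set of $Q$ contained in a member of $Y$ lies in $Z$.

(c) Such a partition has five intervals, and their bottoms must be the five $2$-sets. By (b), four different intervals then have bottoms in $Z$, which is impossible.

(d) Add the generators of $M(U)$ in the listed order. The successive colon ideals are
$$0,\ (x_1),\ (x_2),\ (x_1,x_2),\ (x_2,x_4),\ (x_1,x_3).$$
For $M(W)$ they are $0,(x_4),(x_3)$. Koszul complexes give $\operatorname{pd}M(U)\le2$, $\operatorname{pd}M(W)\le1$, and $\delta\le4$ for both. Now use $M(Q)=M(U)/M(W)$ and $M(A)=S/M(U)$. ∎

## 3. Balls and spheres: proof of Theorem A

Let $K$ be the cycle on $41$ vertices, viewed as a simplicial complex. Inside the join of $41$ copies of $X$, consider the polyhedral join
$$B=\bigl\{(F_1,\dots,F_{41})\in X^{41}:\ \{i:F_i\in Q\}\in K\bigr\}.$$
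It has $246$ vertices, and all its facets have size $2\cdot4+39\cdot3=125$.

**$B$ is a PL ball.** The closure of $\partial X\setminus A$ is a disc. Extending by coning, first over this disc and then over $X$, gives a PL homeomorphism from $X$ to the cone $v*A$ that fixes $A$. The join of $41$ such homeomorphisms carries $B$ onto $K*A^{*41}$. This is a join of a PL sphere with PL balls, hence a PL ball.

**$B$ is not partitionable.** Suppose that it is partitioned into intervals whose tops are facets. A *line in direction $i$* is obtained by fixing $F_j\in A$ for all $j\ne i$ and letting $F_i$ range over $X$. There are $41\cdot20^{40}$ lines, all contained in $B$.

Call such a line *spoiled* if a single interval contains two of its points, one with $F_i\in A$ and one with $F_i\in Q$. The first point lies in $A^{41}$, and the top $T$ of its interval has $T_i\in Q$. A face of $B$ has at most two coordinates in $Q$. So each point of $A^{41}$ accounts for at most two spoiled lines, and their number is at most
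$$2\cdot20^{41}<41\cdot20^{40}.$$

Choose an unspoiled line. Slicing along it partitions $Q$ into intervals $[R_i,T_i]$. Each $T_i$ is a facet of $X$, since otherwise the facet $T$ could be enlarged within $B$. This contradicts Lemma 1(c).

**Spheres.** Given $d\ge125$, let $r=\lfloor d/125\rfloor$. Let $B'$ be the join of $r$ copies of $B$ and a simplex with $d-125r$ vertices. This is a PL $(d-1)$-ball.

Take any interval partition of $B'$, and let $T$ be the top of the interval containing a uniformly random face. Every slice in the direction of the $j$th copy of $B$ gives an interval partition of $B$. Hence at least one of the $|B|$ points of that slice lies in an interval with $|T_j|\le124$. Summing over $j$ gives
$$\mathbb E|T|\le d-r/|B|.$$
So every interval partition of $B'$ has a top of size at most $d-r/|B|$.

Now let $\Sigma=B'\cup(v*\partial B')$, a PL $(d-1)$-sphere. An interval partition of $\Sigma$ restricts to one of $B'$, and each surviving top loses at most the vertex $v$. By (1),
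$$\operatorname{sdepth}\Bbbk[\Sigma]\le d+1-\lfloor d/125\rfloor/|B|.$$
This proves the theorem for any positive $\varepsilon<1/(125|B|)$. ∎

## 4. Relabeling a supporting poset by ideals

For a nonconstant monotone function $f:\{0,1\}^m\to\{0,1\}$, put $I_f=M(f^{-1}(1))$. Write $f\circ h$ for $f(h,\dots,h)$, with the copies of $h$ on disjoint blocks of variables.

The next lemma replaces the monomial labels of a Clark–Tchernev poset by ideals. Formulas of this kind appear in work of Ayzenberg and of Herzog–Moghimipor–Yassemi.

**Lemma 2.** For nonconstant monotone $f$ and $h$,
$$\operatorname{pd}I_{f\circ h}=\max\{\,i+|b|\operatorname{pd}I_h:\ \beta_{i,b}(I_f)\ne0\,\}.$$
Consequently $1+\operatorname{pd}I_{f\circ h}\le\delta(I_f)\,(1+\operatorname{pd}I_h)$.

*Proof.* By [CT, Theorem 6.1], a labeled hcw-poset $P$ supports the minimal resolution of $I_f$. It has $\beta_{i,b}(I_f)$ elements of dimension $i$ with label $b\subseteq[m]$. The poset $P_{\deg\le z}$ is empty if $f(z)=0$. Its augmented conic chain complex is exact if $f(z)=1$.

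Let $J_j$ be the $j$th copy of $I_h$, and put $J_b=\prod_{j\in b}J_j$. In the conic chain complex, replace each basis element with label $b$ by $J_b$. Replace each nonzero matrix entry by that scalar times the inclusion of ideals.

A monomial $u$ lies in $J_b$ exactly when $b\subseteq z(u):=\{j:u\in J_j\}$. Thus the strand of the new complex in the degree of $u$ is the conic complex of $P_{\deg\le z(u)}$. The new complex therefore resolves $I_{f\circ h}$.

Let $G_j$ be the minimal resolution of $J_j$ over the polynomial ring $S_j$ of its block. The chain map $G_j\to J_j\subset S_j$ vanishes modulo the variables. Tensoring gives minimal resolutions $G_b$ of $J_b$, of length $|b|\operatorname{pd}I_h$. It also gives lifts $G_b\to G_{b'}$ of the inclusions for $b'\subseteq b$. These lifts are compatible with composition, and they vanish modulo the variables when $b'\ne b$.

Only the case $b'\neq b$ occurs in the differential, because the resolution of $I_f$ is minimal. So the total complex is a minimal free resolution, which gives the formula. The inequality follows because $\beta_{i,b}(I_f)\ne0$ implies $i+1\le|b|\le\delta(I_f)$. ∎

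## 5. A polynomial gap: proof of Theorem B

We define a lower bound for interval partitions that multiplies under composition. We then construct a function for which this bound exceeds $\delta$. The method draws on query complexity: Wegener's monotone address function, the cheat sheets of Aaronson–Ben-David–Kothari, and the composition arguments of Göös–Jayram and Ben-David–Kothari.

### A multiplicative lower bound

Let $\kappa$ be either codimension or corank. Call $f$ **$\rho$-hard for $\kappa$** if there is a random pair $(w^0,w^1)$, with $f(w^0)=0$ and $f(w^1)=1$, that has the following property. For each $v\in\{0,1\}$ and each family $\mathcal P$ of disjoint intervals covering $f^{-1}(v)$, the member $C$ containing $w^v$ satisfies
$$\mathbb E\,\kappa(C)\ge\rho\,\Pr[w^{1-v}\notin C]. \tag{2}$$
The intervals are allowed to contain points outside $f^{-1}(v)$.

If $\mathcal P$ partitions exactly $f^{-1}(v)$, the probability in (2) is $1$. So by (1), $\rho$-hardness for corank implies
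$$\operatorname{spd}I_f\ge\rho\quad\text{and}\quad\operatorname{spd}S/I_f\ge\rho. \tag{3}$$

**Lemma 3.** If $f$ is $\rho$-hard for codimension and $h$ is $\rho'$-hard for corank, then $f\circ h$ is $\rho\rho'$-hard for corank.

*Proof.* Take the pair $(w^0,w^1)$ for $f$ and copies $(u_i^0,u_i^1)$ of the pair for $h$, all independent. Put $\phi(z)=(u_i^{z_i})_i$. We use the pair $(\phi(w^0),\phi(w^1))$.

Fix $v$ and a disjoint family $\mathcal P$ covering $(f\circ h)^{-1}(v)$. Write $w=w^v$, and let $C=\prod_i C_i$ be the member containing $\phi(w)$.

First condition on $w$ and on all pairs $u_j$ with $j\ne i$. Slicing $\mathcal P$ in block $i$ gives a disjoint family covering $h^{-1}(w_i)$. Apply the hardness of $h$, average, and sum over $i$:
$$\mathbb E\operatorname{corank}C\ \ge\ \rho'\,\mathbb E\,\#\{i:u_i^{1-w_i}\notin C_i\}\ =\ \rho'\,\mathbb E\operatorname{codim}\phi^{-1}(C).$$

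Now condition instead on all the pairs $u_i$. The nonempty preimages under $\phi$ of members of $\mathcal P$ are disjoint intervals covering $f^{-1}(v)$. The hardness of $f$ gives
$$\mathbb E\operatorname{codim}\phi^{-1}(C)\ge\rho\Pr[\phi(w^{1-v})\notin C].$$
Combining the two inequalities proves the lemma. ∎

### An inequality on six points

Define $q:\Omega\to\{-1,0,1\}$ to be $-1$ on $A$, $0$ on $Q$, and $1$ on $W$. This map is monotone.

**Lemma 4.** There are probability measures $\pi,\mu$ on $\Omega$ with $\pi(A)=\pi(W)$, and constants $0<\theta<1<\lambda$, such that
$$\pi\bigl(D\cap q^{-1}(j)\bigr)\le\theta\,\lambda^{\operatorname{codim}D-4}\,\mu(D)$$
for every interval $D\subseteq\Omega$ and every $j\in\{-1,0,1\}$.

*Proof.* Let $\pi$ give mass $10^{-5}$ to each of $A$ and $W$, and the remaining mass to $Q$, uniformly within each set. The signed measure
$$\psi=\tfrac1{64}+\mathbf 1_Z-\mathbf 1_Y$$
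has total mass $1+3-4=0$. For small $\eta>0$, the measure $\mu=\pi+\eta\psi$ is therefore a probability measure with full support. Put $\lambda=1+40\eta$ and
$$\Phi(\eta)=\lambda^{\operatorname{codim}D-4}\mu(D)-\pi(D\cap q^{-1}(j)).$$

If $D\not\subseteq q^{-1}(j)$, then $\Phi(0)>0$. Otherwise $\Phi(0)=0$ and
$$\Phi'(0)=\psi(D)+40(\operatorname{codim}D-4)\,\pi(D).$$
This derivative is positive in each possible case:

- If $D\subseteq A$ or $D\subseteq W$, it is at least $\frac1{64}-160\cdot10^{-5}>0$.
- If $D\subseteq Q$ has codimension $4$, then $\psi(D)>0$ by Lemma 1(b).
- If $D\subseteq Q$ has codimension at least $5$, then $\psi(D)>-1$ by Lemma 1(b), while $40\pi(D)>1$.

There are finitely many pairs $(D,j)$, so one small $\eta>0$ makes every $\Phi(\eta)$ positive. Then take $\theta<1$ close enough to $1$. ∎

### The base function

Let $r$ be even, and let $E=\{a\in\{-1,0,1\}^r:\sum_i a_i=0\}$. For $x\in\Omega^r$, put $a(x)=(q(x_1),\dots,q(x_r))$. Define $g$ on $\Omega^r\times\{0,1\}^E$ by
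$$g(x,y)=\begin{cases}1&\text{if }\sum_i q(x_i)>0,\\ y_{a(x)}&\text{if }\sum_i q(x_i)=0,\\ 0&\text{if }\sum_i q(x_i)<0.\end{cases}$$
Increasing $x$ either leaves $a(x)$ unchanged or strictly increases its sum. Hence $g$ is monotone.

**Lemma 5.** Over every field, $\delta(I_g)\le4r+1$. For large even $r$, the function $g$ is $\rho$-hard for codimension for some $\rho>4r+1$.

*Proof.* Split $g^{-1}(1)$ according to the value of $a(x)$, and list the pieces in order of decreasing sum. The initial unions are up-sets, so they define a filtration of $I_g$. Each quotient has the form
$$M(q^{-1}(a_1))\otimes\dots\otimes M(q^{-1}(a_r))\otimes M(C'),$$
where $C'$ is an interval of codimension at most $1$. Lemma 1(d) gives $\delta(I_g)\le4r+1$.

For hardness, choose $\gamma>0$ with $\sigma:=\theta\lambda^\gamma<1$, and put $L=(4+\gamma)r$. Let $\nu$ be the uniform measure on $\{0,1\}^E$.

Under $\pi^r$, the two half-sums of $a(x)$ are independent and have the same symmetric distribution on $r+1$ values. By Cauchy–Schwarz, $\Pr[a(x)\in E]\ge1/(r+1)$.

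Draw $(x,y)$ from $\pi^r\times\nu$ conditioned on $a(x)\in E$. Obtain $w^v$ by setting $y_{a(x)}=v$. Then $g(w^v)=v$, and the law of $w^v$ is pointwise at most $(2r+2)(\pi^r\times\nu)$.

Consider a fixed interval $C=D_1\times\dots\times D_r\times C'$ of codimension at most $L$. If $w^v\in C$ and $w^{1-v}\notin C$, then $a(x)$ is one of the at most $L$ coordinates that are constant on $C'$. Summing over those coordinates $a$ and using Lemma 4,
$$\begin{aligned}\Pr[w^v\in C,\ w^{1-v}\notin C]&\le(2r+2)\,\nu(C')\sum_a\prod_{i=1}^r\pi\bigl(D_i\cap q^{-1}(a_i)\bigr)\\&\le(2r+2)\,L\,\theta^r\lambda^{L-4r}\,(\mu^r\times\nu)(C)\\&=\xi\cdot(\mu^r\times\nu)(C),\end{aligned}$$
where $\xi=(2r+2)L\sigma^r$.

Now let $\mathcal P$ be a disjoint family covering $g^{-1}(v)$. Let $e$ be the expected codimension of the member containing $w^v$, and let $p$ be the probability that this member omits $w^{1-v}$. By disjointness, the members of codimension at most $L$ contribute at most $\xi$ to $p$. Therefore $e\ge L(p-\xi)$.

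If $p=0$, then (2) is trivial. If $p>0$, the whole cube is not a member of $\mathcal P$, so $e\ge1$. Then
$$Lp\le e+L\xi\le(1+L\xi)\,e.$$
Thus $g$ is $\rho$-hard with $\rho=L/(1+L\xi)$. Since $L\xi\to0$ as $r\to\infty$, we have $\rho>4r+1$ for large $r$. ∎

### Completion of the proof

Fix $r$, $g$ and $\rho$ as in Lemma 5. Let $f_0$ be the OR of two variables.

This function is $\frac12$-hard for corank, using $w^0=00$ and $w^1$ uniform on $\{10,01\}$. For $v=0$, an interval containing $00$ but not $w^1$ has positive corank. For $v=1$, suppose the expected corank is below $\frac12$. Then the intervals containing $10$ and $01$ both contain $11$. They therefore coincide and equal the whole square, so the probability in (2) is $0$.

Put $f_j=g\circ f_{j-1}$ and $I_j=I_{f_j}$. Lemmas 2, 3 and 5, together with (3), give
$$\operatorname{pd}S/I_j\le2(4r+1)^j,\qquad \min\{\operatorname{spd}I_j,\ \operatorname{spd}S/I_j\}\ge\tfrac12\rho^{\,j}.$$
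Take $1<\alpha<\log\rho/\log(4r+1)$ and $d=2(4r+1)^j$ with $j$ large. ∎

## 6. A small counterexample for ideals: proof of Theorem C

We apply the pigeonhole gluing of [DGKM] in three directions at once, on the Alexander dual side. Assign sets of colors to the six points:
$$\ell(1)=\ell(5)=\{a\},\quad \ell(2)=\ell(6)=\{b\},\quad \ell(3)=\{a,c\},\quad \ell(4)=\{b,c\}.$$
Put $\ell(F)=\bigcup_{v\in F}\ell(v)$, and call $F$ *full* if $\ell(F)=\{a,b,c\}$. Thus $F$ is full exactly when it meets each of $135$, $246$ and $34$, that is, when $[6]\setminus F\notin W$.

Let $N=11$. Take a variable for each pair $(v,s)$ with $v\in[6]$ and $s\in[N]^{\ell(v)}$. There are $4N+2N^2=286$ variables. For $t\in[N]^{\{a,b,c\}}$, put $F_t=\{(v,t|_{\ell(v)}):v\in F\}$. Define
$$\Gamma=\{F_t:\ [6]\setminus F\in U,\ t\in[N]^{\{a,b,c\}}\},\qquad I=I^\Gamma.$$
The face $F_t$ determines, and is determined by, $F$ and $t|_{\ell(F)}$. Group the faces into *layers* according to the pair $(\ell(F),t|_{\ell(F)})$.

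**Projective dimension.** Adding layers in order of increasing $|\ell(F)|$ gives a chain of subcomplexes, hence a filtration of $I$. Up to shifts and the adjunction of free variables, its quotients are the following modules over $R=\Bbbk[x_1,\dots,x_6]$.

| Sets $F$ in the layer | Module |
|---|---|
| $F=\emptyset$ | $R$ |
| $\emptyset\ne F\subseteq15$ | $R/(x_1x_5)$ |
| $\emptyset\ne F\subseteq26$ | $R/(x_2x_6)$ |
| $F\subseteq1256$, meeting both $15$ and $26$ | $R/(x_1x_5,x_2x_6)$ |
| $3\in F\subseteq135$ | $R/(x_3)$ |
| $4\in F\subseteq246$ | $R/(x_4)$ |
| $F$ full | $M(Q)$ |

All have projective dimension at most $2$, so $\operatorname{pd}I\le2$.

**Stanley depth.** Suppose $\Gamma$ has an interval partition with all bottoms of size at most $2$. The number of non-full faces of size at most $2$ is
$$1+(4N+2N^2)+(2N+8N^2)=1277.$$
There are $N^3=1331$ full layers. An interval meets at most one of them, because its top then determines $t$. So some full layer meets no interval with a non-full bottom.

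Every interval meeting this layer lies inside it. Taking complements partitions $Q$ into intervals with tops of size $4$, contradicting Lemma 1(c). Hence $\operatorname{spd}I\ge3$. ∎

## 7. Herzog's conjecture: proof of Theorem D

Let $\Delta$ be the graph on $[6]$ with edges $12,13,14,23,24$, viewed as a complex. The vertices $5$ and $6$ are isolated.

Fix $c\ge2$, and take disjoint ordered blocks $V_1,\dots,V_6$ of large size $N$. For $F\subseteq\bigcup_i V_i$, put $z(F)=\{i:|F\cap V_i|\ge c\}$. Let $\Gamma=\{F:z(F)\in\Delta\}$ and $I=I^\Gamma$. It suffices to prove
$$\operatorname{spd}S/I\le5c,\qquad \operatorname{spd}I\ge6(c-1).$$

**Upper bound.** The $52$ non-faces of $\Delta$ are partitioned by $[56,123456]$, $[34,1234]$, the eight intervals
$$\begin{gathered}[123,1235],\ [45,145],\ [15,125],\ [1245,12345],\\ [25,245],\ [35,345],\ [135,1345],\ [235,2345],\end{gathered}$$
and the images of these eight under the permutation $(3\,4)(5\,6)$. All have codimension at most $5$.

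The preimage of each under $z$ is a product of six factors. At most five have the form $\{F:|F|<c\}$ or $\{F:|F|\ge c\}$, and the others are whole cubes. Partition the first kind into singletons. Partition the second kind according to the first $c$ elements of $F$. Taking products partitions the non-faces of $\Gamma$ into intervals with bottoms of size at most $5c$.

**Lower bound.** Take any interval partition of $\Gamma$. A face has *type $0$* if it has $c-1$ elements in every block. For $j=5,6$, it has *type $j$* if it has $c$ elements in block $j$ and $c-1$ in the others. The *pattern* of a face records which of its positions, in each ordered block, belong to the bottom of its interval.

For large $N$, the product Ramsey theorem gives $c$-element subsets $V_i'\subseteq V_i$ such that faces of the same type inside $\bigcup_i V_i'$ have the same pattern. We work inside these subsets.

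For $j=5,6$, the pattern of type $j$ contains every position in every block $i\ne j$. Suppose it omits position $s$ in block $i$. Take two faces of type $j$ that agree outside block $i$ and omit, respectively, the $s$th and $(s+1)$st elements of $V_i'$. They differ only in position $s$, so they have the same bottom and lie in the same interval. Their union is then a face of $\Gamma$. This gives $\{i,j\}\in\Delta$, a contradiction.

If the pattern of type $5$ or type $6$ contains all positions, we have a bottom of size greater than $6(c-1)$. Otherwise, for each $j=5,6$, delete a non-bottom element from block $j$ of a face of type $j$. This gives a face of type $0$ with the same bottom. So the pattern of type $0$ contains all positions outside block $5$ and all positions outside block $6$. Its bottom has size $6(c-1)$. ∎

## 8. Supporting spaces: proof of Theorem E

**(a)** Let $I_f$ be the Stanley–Reisner ideal of the six-vertex projective plane, the running example of [CT]. Its nonzero Betti numbers occur at
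$$(i,|b|)=(0,3),\ (1,4),\ (2,5),$$
and, only in characteristic $2$, also at $(2,6)$ and $(3,6)$.

Start with the ideal $(x)$ and compose repeatedly with $f$. By Lemma 2, the projective dimensions satisfy $p_0=0$, with $p_{j+1}=6p_j+3$ in characteristic $2$ and $p_{j+1}=5p_j+2$ otherwise. Solving the recurrences gives the stated values.

**(b)** The argument is a cell-attachment induction in the style of Eilenberg–Ganea. We may assume that $\Bbbk$ is a prime field.

Choose a minimal presentation of $I$ by binomial syzygies. It defines a labeled graph $G$ on the minimal generators, such that $G_{\le b}$ is connected when $x^b\in I$ and empty otherwise. Let $\mathcal X^2$ be the suspension of $G$. Label both suspension points by $0$, and take one as the base vertex. The relative cellular chain complex homogenizes to the part $F_0\leftarrow F_1\leftarrow F_2$ of the minimal resolution of $S/I$. Moreover, $\mathcal X^2_{\le b}$ is simply connected whenever $x^b\in I$.

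Suppose $\mathcal X^j$ realizes the resolution through $F_j$, where $j\ge2$. For $x^b\in I$, the finite complex $T=\mathcal X^j_{\le b}$ is simply connected, and
$$\widetilde H_i(T;\Bbbk)=0\quad(i<j),\qquad H_j(T;\Bbbk)=(\ker\partial_j)_b.$$
Its reduced integral homology groups below degree $j$ are therefore finite, of order invertible in $\Bbbk$. By Serre's Hurewicz theorem modulo this class of groups, the cokernel of $\pi_j(T)\to H_j(T;\mathbb Z)$ belongs to the same class. By universal coefficients, classes of maps $S^j\to T$ span $H_j(T;\Bbbk)$.

For $x^b\notin I$, the module $\ker\partial_j$ vanishes in degree $b$. We can thus choose minimal homogeneous generators of $\ker\partial_j$ that are all represented by maps $S^j\to\mathcal X^j_{\le b}$. Attach a $(j+1)$-cell with label $b$ along each. This realizes the next step of the minimal resolution. The process stops by Hilbert's syzygy theorem. ∎

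## References

- [CT] T. Clark, A. Tchernev, *Minimal free resolutions of monomial ideals and of toric rings are supported on posets* (the source paper).
- [DGKM] A. Duval, B. Goeckner, C. Klivans, J. Martin, *A non-partitionable Cohen–Macaulay simplicial complex*, Adv. Math. 299 (2016).
- [H] J. Herzog, *A survey on Stanley depth*, Lecture Notes in Math. 2083 (2013).
- [HVZ] J. Herzog, M. Vladoiu, X. Zheng, *How to compute the Stanley depth of a monomial ideal*, J. Algebra 322 (2009).
- [K] L. Katthän, *Betti posets and the Stanley depth*, Arnold Math. J. 2 (2016).
- [MT] J. Matoušek, M. Tancer, *Dimension gaps between representability and collapsibility*, Discrete Comput. Geom. 42 (2009).
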